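\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\env}{env}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Toeplitz determinants with large Fisher--Hartwig exponents:
uniform asymptotic expansions by means of Whittaker functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An asymptotic expansion is obtained for the $n\times n$ Toeplitz determinant of a symbol with an analytic factor $e^V$ and any fixed set of Fisher--Hartwig singularities. It holds uniformly when the complex exponents and the function $V$ are bounded by $cn$, where $c>0$ is a constant, and the exponents may grow at unrelated rates. The expansion is a sum over the representations of the symbol. Its coefficients are polynomials in the exponents, error bounds are supplied for each truncation, and a suitable truncation is exponentially accurate. It follows that the Basor--Tracy formula, previously known for bounded exponents, holds for exponents that are $o(n^{1/3})$, and that this order is sharp. The approximants at the singularities are Whittaker functions in which either or both parameters may be large. For positive symbols the orthogonal polynomials are also approximated throughout the complex plane.
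\end{abstract}

\section{Introduction}

This paper concerns the Toeplitz determinant
\begin{equation}
D_n(f)=\det\left(\frac1{2\pi}\int_0^{2\pi}
f(e^{i\theta})e^{-i(p-q)\theta}\,d\theta\right)_{p,q=1}^{n},
\qquad D_0(f)=1,
\end{equation}
for a symbol $f=f_+f_-$ of Fisher--Hartwig type, so that
\begin{equation}\label{symbol}
f_+(z)=e^{V_+(z)}\prod_{j=1}^m\Bigl(1-\frac z{z_j}\Bigr)^{a_j},
\qquad
f_-(z)=e^{V_-(z)}\prod_{j=1}^m\Bigl(1-\frac{z_j}z\Bigr)^{b_j}.
\end{equation}
The $z_j=e^{i\theta_j}$ are distinct points of the unit circle, and powers take their principal values. The function $V=V_++V_-$ is analytic near the circle, and $V_+$ and $V_-$ consist of the positive and negative powers in its Laurent series. We assume $\Re(a_j+b_j)>-1$, which makes $f$ integrable. The customary root and jump exponents are $\alpha_j=\frac12(a_j+b_j)$ and $\beta_j=\frac12(a_j-b_j)$.

Such determinants give correlations in the Ising model and counting statistics of free fermions. By Heine's integral they also give the joint moments of the characteristic polynomial of a random unitary matrix. Their behavior near $z_j$ is governed by Whittaker's equation with $\mu=\alpha_j$ and $\kappa=-\beta_j\pm\frac12$. Dunster \cite{Du26} recently obtained expansions of the Whittaker functions that are uniform as one parameter ranges from zero to a size comparable with the other. He deduced expansions of the Laguerre polynomials in which the exponent of the weight can be as large as a multiple of the degree. We seek the same kind of uniformity when the weight has several singularities and a general analytic factor, and the problem no longer reduces to a classical differential equation.

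For fixed exponents the basic approximation is
\begin{multline}\label{FH}
F_n(a,b)=\exp\Bigl(\sum_{l\ge1}lV_lV_{-l}\Bigr)
\prod_{i\ne j}\Bigl(1-\frac{z_j}{z_i}\Bigr)^{-a_ib_j}\\
\times\prod_{j=1}^m n^{a_jb_j}e^{-b_jV_+(z_j)-a_jV_-(z_j)}
\frac{G(1+a_j)G(1+b_j)}{G(1+a_j+b_j)},
\end{multline}
where $V_l$ are the Laurent coefficients of $V$ and $G$ is Barnes' function. Following work of Widom, Basor, and B\"ottcher and Silbermann, Ehrhardt \cite{Eh} (see also \cite[Thm.~1.1]{DIK}) proved that
\begin{equation}\label{Ehr}
D_n(f)=F_n(a,b)\{1+o(1)\}\qquad(n\to\infty)
\end{equation}
for fixed $f$, provided that $|\Re(\beta_i-\beta_j)|<1$ for all $i,j$ and no $a_j$ or $b_j$ is a negative integer. In general other representations of the symbol contribute. Put
\[
\mathcal L=\{k\in\mathbb Z^m:k_1+\dots+k_m=0\},\qquad
\omega_k=z_1^{k_1}\cdots z_m^{k_m}.
\]
For $k\in\mathcal L$, replacing $(a,b)$ by $(a+k,b-k)$ merely divides $f$ by $\omega_k$. Basor and Tracy \cite{BT} conjectured that $D_n(f)$ is asymptotic to the sum of the largest of the terms $\omega_k^nF_n(a+k,b-k)$. Deift, Its and Krasovsky \cite{DIK} proved this in the nondegenerate case. Kozlowski \cite{Ko} found subleading terms and conjectured that the complete expansion is a sum over all $k$; see also \cite{IAC}. Later work allows the points $z_j$ to merge \cite{CK,Fa}, or a real $V$ to be of order $n$ \cite{BCL}. In all of these results the exponents are bounded.

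Less is known when the exponents grow. There are exact formulas for one singularity with $V=0$ \cite{BS} and for rational symbols \cite{Da}. For the sine kernel determinant, a continuous analogue with two opposite imaginary jump exponents, Bothner, Deift, Its and Krasovsky \cite{BDIK} extended the counterpart of \eqref{Ehr} up to the cube root of the large parameter, and found theta function asymptotics for larger jumps. Jumps of the other sign and of logarithmic size are treated in \cite{Az}, and very strong jumps in \cite{CC}. For random normal matrices, integer exponents up to order $n$ are treated in \cite{LW}. We know of no corresponding result for the general symbol \eqref{symbol}.

We shall prove that
\begin{equation}\label{informal}
D_n(f)\sim\sum_{k\in\mathcal L}\omega_k^n\,F_n(a+k,b-k)
\exp\Bigl\{\sum_{s\ge1}\frac{E_s(a+k,b-k)}{n^s}\Bigr\}
\end{equation}
uniformly for complex $a_j$, $b_j$ and $V$ of size at most $cn$. Here $E_s$ is a polynomial of degree at most $s+2$, and the error is exponentially small after a suitable truncation. The precise statement is Theorem~\ref{thm:main}.

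The following notation is used throughout. Let $U_j(\delta)=\{z_je^x:|x|<\delta\}$; near $z_j$ we always write $z=z_je^x$. Fix $r\in(0,\frac17)$ so that the sets $U_j(7r)$ are disjoint. We suppose that $V$ is analytic for $|\ln|z||<7r$, and that $\Lambda\ge1$ is any number with
\begin{equation}
|a_j|\le\Lambda,\qquad |b_j|\le\Lambda,\qquad
|V(z)|\le\Lambda\quad(|\ln|z||<7r).
\end{equation}
Positive constants $C$, $C_i$, $c$, and those implied by $\OO$, depend only on $r$ and the points $z_j$. Also $\sigma_3=\operatorname{diag}(1,-1)$, and $|k|$ is the Euclidean norm.

In Section~\ref{sec:LG} we derive Liouville--Green (LG) expansions of the Whittaker functions for complex parameters. In Section~\ref{sec:exact} we write $D_n(f)$ exactly as a convergent sum over $\mathcal L$ of shifts of one function $Z_n$. The purpose of this step is to avoid the zeros of $D_n(f)$, since each term of the sum can be computed from a problem that is close to the trivial one. That computation is made in Section~\ref{sec:uniform} and leads to Theorems~\ref{thm:block} and~\ref{thm:main}. In Section~\ref{sec:positive} we treat positive symbols and their orthogonal polynomials.

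\section{LG expansions of the Whittaker functions}\label{sec:LG}

In this section $a$ and $b$ are scalars, and $\gamma=1+a+b$. With Kummer's function $U$ and Olver's entire function $\mathbf M$ \cite[\S13.2]{DLMF}, define
\begin{gather*}
u(\zeta)=(-\zeta)^b\begin{pmatrix}U(b,\gamma,-\zeta)\\ aU(1+b,\gamma,-\zeta)\end{pmatrix},
\qquad
v(\zeta)=\zeta^a\begin{pmatrix}bU(1+a,\gamma,\zeta)\\ U(a,\gamma,\zeta)\end{pmatrix},\\
y(\zeta)=\Gamma(1+a)\begin{pmatrix}\mathbf M(1+a,\gamma,\zeta)\\ -\mathbf M(a,\gamma,\zeta)\end{pmatrix},
\qquad
\rho_0(\zeta)=\frac{\Gamma(1+b)}{\Gamma(1+a)}e^\zeta(-\zeta)^a\zeta^{-b}.
\end{gather*}
Wherever $y$ or $\rho_0$ occurs, $a$ and $b$ are not negative integers. Apart from elementary factors, the entries of $u$, $v$ and $y$ are $W_{-\kappa,\mu}(-\zeta)$, $W_{\kappa,\mu}(\zeta)$ and $M_{\kappa,\mu}(\zeta)$, where $2\mu=a+b$ and $2\kappa=b-a\pm1$. For nonreal $\zeta$ the connection formula \cite[Eq.~13.2.41]{DLMF} reads
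\begin{equation}\label{conn}
u-\frac v{\rho_0}=e^{-\zeta}\zeta^by=:\hat u,\qquad
v-\rho_0u=-\frac{\Gamma(1+b)}{\Gamma(1+a)}(-\zeta)^ay=:\hat v .
\end{equation}
Thus $\hat u$ and $v$ are analytic off $(-\infty,0]$, while $u$ and $\hat v$ are analytic off $[0,\infty)$.

By the recurrence and differentiation formulas of \cite[\S13.3]{DLMF}, both $v$ and $e^\zeta(-\zeta)^a\zeta^{-b}u$ satisfy
\begin{equation}\label{system}
w'=\mat{1+(a-b)/\zeta}{-b/\zeta}{-a/\zeta}{0}w .
\end{equation}
The matrix $(u,v)$ tends to $I$ as $\zeta\to\infty$, so Abel's identity gives $\det(u,v)=1$.

The ratio of the components of a solution of \eqref{system} satisfies
\begin{equation}\label{riccati}
q'=q+\{(a-b)q+aq^2-b\}/\zeta .
\end{equation}
This has the formal solution $\sum_{s\ge1}q_s\zeta^{-s}$, in which
\begin{equation}\label{qs}
q_1=b,\qquad q_{s+1}=-(s+a-b)q_s-a\sum_{i=1}^{s-1}q_iq_{s-i}.
\end{equation}
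As in \cite{Du20,Du26}, we keep the large part of the expansion in an exponent. Let $L$ be a positive integer with $|a|,|b|\le L$, and set
\[
q(\zeta)=\sum_{s=1}^L\frac{q_s}{\zeta^s},\qquad
\ell(\zeta)=a\sum_{s=1}^L\frac{q_s}{s\zeta^s}.
\]
Let $\tilde q$ and $\tilde\ell$ be the same functions with $(a,b,\zeta)$ replaced by $(b,a,-\zeta)$, and put
\begin{equation}\label{Ph}
P=(1-q\tilde q)^{-1/2}\mat1q{\tilde q}1,\qquad
h=\tfrac12(\tilde\ell-\ell)=-\frac{ab}\zeta+\cdots .
\end{equation}

\begin{lemma}\label{lem:LG}
For $|\zeta|\ge CL$ we have $P=I+\OO(L/\zeta)$ and $h=\OO(L^2/\zeta)$. If in addition $\zeta$ is not real, then
\[
(u,v)\,e^{-h\sigma_3}=P+\OO\bigl\{(CL/|\zeta|)^{L+1}\bigr\}.
\]
\end{lemma}

\begin{proof}
For $s\le L$ the recursion \eqref{qs} is majorized by that for the equation $Q=2L(1+Q)^2/\zeta$. Hence $|q_s|\le(8L)^s$, which gives the first two bounds. The same majorant shows that $q$ satisfies \eqref{riccati} up to a residual $\mathcal E(\zeta)=\OO\{(8L/|\zeta|)^{L+1}\}$.

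Let $\Im\zeta>0$, and consider the ray $\xi(\sigma)=\zeta+\sigma e^{\pi i/3}$, $\sigma\ge0$, on which $|\xi|\ge\frac12(|\zeta|+\sigma)$. The function $q+\delta$ solves \eqref{riccati} on this ray if
\[
\delta(\xi)=-\int_\xi^\infty e^{\xi-w}
\Bigl\{\mathcal E+\frac{(a-b+2aq)\delta+a\delta^2}{w}\Bigr\}dw .
\]
Here $|e^{\xi-w}|=e^{-|w-\xi|/2}$. For $|\zeta|\ge CL$ the right side is therefore a contraction on a ball $|\delta(\xi(\sigma))|\le C'\{16L/(|\zeta|+\sigma)\}^{L+1}$, in the corresponding weighted supremum norm. The vector
\[
\begin{pmatrix}q+\delta\\1\end{pmatrix}
\exp\Bigl\{\ell(\xi)+a\int_\xi^\infty\frac{\delta(w)}w\,dw\Bigr\}
\]
solves \eqref{system} and tends to $(0,1)^T$ along the ray. It equals $v$, because every solution independent of $v$ is unbounded there. Hence $ve^{-\ell}=(q,1)^T+\OO\{(16L/|\zeta|)^{L+1}\}$. For $\Im\zeta<0$ we use the direction $e^{-\pi i/3}$. By symmetry, $ue^{-\tilde\ell}=(1,\tilde q)^T$ with the same error.

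Finally, $\ell+\tilde\ell+\ln(1-q\tilde q)$ is analytic and $\OO(L)$ for $|\zeta|\ge CL$. Since $\det(u,v)=1$, it vanishes to order $L+1$ at infinity. By Schwarz's lemma it is $\OO\{(CL/|\zeta|)^{L+1}\}$, and the result follows.
\end{proof}

\section{An exact sum over representations}\label{sec:exact}

We now construct a function $\tau_n(t)$, analytic for $t\in(\mathbb C\setminus\{0\})^m$, that equals $D_n(f)$ at $\mathbf 1=(1,\dots,1)$. Its Laurent coefficients will be the terms of \eqref{informal}. Fourier series of this kind are familiar for isomonodromic tau functions \cite{GIL}.

\subsection{A determinant for $\db$ problems}

Let $A$ be a smooth traceless $2\times2$ matrix function supported in $|z|<2$, and consider
\begin{equation}\label{dbar}
\db R=RA,\qquad R(\infty)=I .
\end{equation}
By Liouville's theorem a solution has determinant $1$, and its existence implies that the homogeneous problem has only the zero solution. Write
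\[
\mathcal CA(z)=\frac1\pi\int\frac{A(w)}{z-w}\,d^2w ,
\]
and let $\mathcal K_A$ be the operator $\phi\mapsto\mathcal C(\phi A)$ on square integrable row vectors in $|z|<2$. Since $\mathcal C$ maps $L^2$ into $H^1$ on this disk, $\mathcal K_A$ lies in the Schatten class of order $3$. Using the regularized determinant \cite[Chap.~9]{Si}, we define
\begin{equation}
\Delta(A)={\det}_3(I-\mathcal K_A)
\exp\Bigl\{-\frac1{2\pi}\int\tr(A\,\partial\mathcal CA)\,d^2z\Bigr\}.
\end{equation}
This is a form of Quillen's determinant \cite{Qu}. It is analytic in $A$ and invariant under constant conjugation. By the Fredholm alternative, \eqref{dbar} is solvable if and only if $\Delta(A)\ne0$. If the $C^1$ norm $\|A\|$ is small, then
\begin{equation}\label{small}
\Delta(A)=1+\OO(\|A\|^2),\qquad R=I+\OO(\|A\|),
\end{equation}
and both are analytic, hence Lipschitz, functions of $A$.

The second formula below is an analogue of Sato's formula for a tau function.

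\begin{lemma}\label{lem:det}
Suppose that $\Delta(A)\ne0$. For any variation $\dot A$,
\begin{equation}\label{var}
\frac{\dot\Delta}{\Delta}=-\frac1\pi\int\tr(R^{-1}\partial R\,\dot A)\,d^2z .
\end{equation}
If $A$ vanishes near $0$ and $A^\sharp=z^{\sigma_3/2}Az^{-\sigma_3/2}$, then
\begin{equation}\label{sato}
\Delta(A^\sharp)=\Delta(A)\,R_{11}(0)
\exp\Bigl\{\frac1\pi\int\frac{A_{11}}z\,d^2z\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
On replacing $A$ by $\lambda A$, each side becomes meromorphic in $\lambda$. We may therefore take $A$ to be small.

Let $\mathcal G_0(w,z)=I/\{\pi(z-w)\}$ and $\mathcal G_{l+1}(w,\cdot)=\mathcal C\{\mathcal G_l(w,\cdot)A\}$. Then
\[
\mathcal G_1(w,z)=\frac{\mathcal CA(z)-\mathcal CA(w)}{\pi(z-w)},\qquad
\sum_{l\ge0}\mathcal G_l(w,z)=\frac{R(w)^{-1}R(z)}{\pi(z-w)} .
\]
The first identity follows from partial fractions. The second holds because both sides vanish at $z=\infty$ and solve $\db\mathcal G=\mathcal GA+\delta_wI$. As $\mathcal G_1$ is bounded, the kernels $\mathcal G_l$ with $l\ge2$ are continuous and their sum converges uniformly. By Taylor's theorem this sum equals $\pi^{-1}(R^{-1}\partial R-\partial\mathcal CA)$ on the diagonal. The variation of $\ln\det_3(I-\mathcal K_A)$ is thus
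\[
-\sum_{l\ge2}\tr(\mathcal K_A^l\mathcal K_{\dot A})
=-\frac1\pi\int\tr\{(R^{-1}\partial R-\partial\mathcal CA)\dot A\}\,d^2z .
\]
The bilinear form $\int\tr(A_1\partial\mathcal CA_2)\,d^2z$ is symmetric, and \eqref{var} follows.

Let $R^\sharp$ correspond to $A^\sharp$, and put $\Pi=\operatorname{diag}(1,0)$. The matrix $W=R^\sharp\operatorname{diag}(z,1)R^{-1}$ is entire. Its behavior at infinity shows that $W=z\Pi+W(0)$ and $W_{22}=1$. Moreover $\det W=z$, and $W(0)$ annihilates the first column of $R(0)$. These facts give $W^{-1}W'=R(0)\Pi/\{zR_{11}(0)\}$. By \eqref{var}, the variation of $\ln\{\Delta(A^\sharp)/\Delta(A)\}$ is
\[
-\frac1{\pi R_{11}(0)}\int\tr\{R(0)\Pi\,R\dot AR^{-1}\}\frac{d^2z}z
+\frac1\pi\int\frac{\dot A_{11}}z\,d^2z .
\]
Since $\dot RR^{-1}=\mathcal C(R\dot AR^{-1})$, the first term equals $\dot R_{11}(0)/R_{11}(0)$. Integration from $A=0$ gives \eqref{sato}.
\end{proof}

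\subsection{Potentials attached to the symbol}

Call $(a,b)$ \emph{generic} if $D_l(f)\ne0$ for every $l$. No $D_l$ vanishes identically in $(a,b)$, as is seen by letting $a_1=b_1\to+\infty$ in Heine's integral with the other exponents zero. Generic exponents are therefore dense. For them there is a matrix $Y$, analytic off the unit circle and of determinant $1$, such that
\begin{equation}\label{jump}
Y_{\rm in}=Y_{\rm out}\mat1{z^{-n}f}01\qquad(|z|=1,\ z\ne z_j)
\end{equation}
and $Yz^{-n\sigma_3}\to I$ at infinity \cite{BDJ}, \cite[\S4]{DIK}. Its first column consists of polynomials, and its second column of the Cauchy transforms of their products with $z^{-n}f$. The entry $Y_{11}$ is the monic orthogonal polynomial $\pi_n$, and
\begin{equation}\label{Y12}
Y_{12}(0)=D_{n+1}(f)/D_n(f).
\end{equation}

For any exponents, a \emph{local solution} is a matrix $Y_j$ of determinant $1$ that is analytic in $U_j(4r)$ off the circle and satisfies \eqref{jump}. We also require its first column to be bounded at $z_j$, and its second column to be bounded there by a multiple of $|x|^{\delta-1}$ for some $\delta>0$. One example is the unit upper triangular matrix whose corner entry is the Cauchy transform of $z^{-n}f$; for $n=0$ this is $Y$ itself. Any two local solutions differ by an analytic left factor, since the singularity of their quotient at $z_j$ is removable.

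We open lenses with a smooth cutoff, in the manner of \cite{MM}. Fix a smooth function $\chi(|z|)$ that equals $1$ for $|\ln|z||\le\frac12r$ and $0$ for $|\ln|z||\ge r$. Put $\rho=z^nf_+/f_-$ and
\begin{equation}\label{X}
X=\begin{cases}
z^{-n\sigma_3}f_-^{\sigma_3}\mat10{\chi/\rho}1&(|z|>1),\\[12pt]
f_+^{\sigma_3}\mat0{-1}10\mat1{\chi\rho}01&(|z|<1).
\end{cases}
\end{equation}
Let $\Omega$ be the exterior of the closed disks $\overline{U_j(2r)}$ on the Riemann sphere. The cuts of $\rho$ do not meet the support of $\chi$ in $\Omega$. By direct multiplication, $Y_jX$ has no jump on the circle, and so it is smooth in $U_j(4r)\cap\Omega$. We also have
\begin{equation}\label{far}
X^{-1}\db X=\mat0{\rho\,\db\chi}00\quad(|z|<1),\qquad
X^{-1}\db X=\mat00{\rho^{-1}\db\chi}0\quad(|z|>1).
\end{equation}

Let $p$ be analytic and free of zeros in $\Omega$, with $p(\infty)=1$, and write $\mathcal D_j=U_j(3r)$. Choose local solutions $Y_j$ and smooth maps $S_j:\overline{\mathcal D_j}\to SL_2(\mathbb C)$ such that
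\[
S_j=Y_jXp^{-\sigma_3}\quad\text{near }\partial\mathcal D_j .
\]
This is possible because $SL_2(\mathbb C)$ is simply connected. We call
\begin{equation}
A=\begin{cases}S_j^{-1}\db S_j&\text{in }\mathcal D_j,\\
p^{\sigma_3}(X^{-1}\db X)p^{-\sigma_3}&\text{elsewhere}\end{cases}
\end{equation}
a \emph{potential of type $p$}. It is smooth and traceless, and its support is a compact subset of $0<|z|<2$. For generic exponents the solution of \eqref{dbar} is
\begin{equation}\label{honest}
R=YY_j^{-1}S_j\quad\text{in }\mathcal D_j,\qquad
R=YXp^{-\sigma_3}\quad\text{elsewhere}.
\end{equation}

Next fix a smooth partition of unity $\psi_1,\dots,\psi_m$ on $\mathbb C$, with $\psi_j=1$ near $\overline{\mathcal D_j}$. For $t\in(\mathbb C\setminus\{0\})^m$ define
\begin{equation}\label{twist}
A(t)=\mat{A_{11}}{A_{12}\sum_jt_j\psi_j}{A_{21}\sum_jt_j^{-1}\psi_j}{A_{22}} .
\end{equation}
In $\mathcal D_j$ this is the conjugate of $A$ by $t_j^{\sigma_3/2}$. Multiplying all the $t_j$ by the same number is a constant conjugation, and leaves $\Delta(A(t))$ unchanged.

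\begin{lemma}\label{lem:gauge}
Let $A$ and $\tilde A$ be potentials of types $1$ and $p$, for the same $f$ and $n$. Let $k_j$ be the winding number of $p$ along $\partial\mathcal D_j$. Then
\[
\Delta(A(t))=\mathrm{const}\cdot t^k\Delta(\tilde A(t)),
\]
where $t^k=\prod_jt_j^{k_j}$, and the constant is nonzero and independent of $t$. When the solutions of \eqref{dbar} exist, $\tilde R=Rp^{-\sigma_3}$ outside the disks $\mathcal D_j$.
\end{lemma}

\begin{proof}
An analytic left factor in $\tilde S_j$ does not affect $\tilde A$, so we may suppose that both potentials come from the same local solutions. Let $\Gamma$ equal $t_j^{\sigma_3/2}S_j^{-1}\tilde S_jt_j^{-\sigma_3/2}$ in $\mathcal D_j$ and $p^{-\sigma_3}$ elsewhere. This matrix is smooth, and $R\mapsto\tilde R=R\Gamma$ transforms one problem into the other. The two determinants therefore have the same zeros.

In $\mathcal D_j$ we have $t_j\partial_{t_j}A(t)=\frac12[\sigma_3,A(t)]$. With $B=R^{-1}\partial R$ we also have $[A(t),B]=\partial A(t)-\db B$. Hence \eqref{var} and Stokes' theorem give
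\begin{equation}\label{tder}
t_j\frac{\partial}{\partial t_j}\ln\Delta(A(t))
=\frac1{4\pi i}\oint_{\partial\mathcal D_j}\tr(\sigma_3R^{-1}dR)
-\frac1\pi\int_{\mathbb C\setminus\bigcup_i\mathcal D_i}
\tr\{B\,t_j\partial_{t_j}A(t)\}\,d^2z .
\end{equation}
On passing to $\tilde A$, the first term decreases by $k_j$. The second term is unchanged, because $\partial_{t_j}A(t)$ is off-diagonal. The set on which the determinants are nonzero is connected, and the lemma follows.
\end{proof}

\subsection{Main identity}

Let $A_0$ be a potential of type $1$ for $n=0$. When $n$ increases by $1$, the matrix $Y_jz^{\sigma_3/2}$ is a local solution and $X$ becomes $z^{-\sigma_3/2}Xz^{-\sigma_3/2}$. Thus $A_n=z^{n\sigma_3/2}A_0z^{-n\sigma_3/2}$ is a potential of type $1$ for the index $n$. Define
\[
\tau_n(t;a,b)=\frac{\Delta(A_n(t))}{\Delta(A_0)}
\exp\Bigl\{-\frac n\pi\int\frac{(A_0)_{11}}z\,d^2z\Bigr\}.
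\]
The denominator is nonzero, since for $n=0$ the matrix $Y$ always exists. By \eqref{sato},
\begin{equation}\label{rec}
\tau_{n+1}(t)=\tau_n(t)R_{11}(0)\qquad(\tau_n(t)\ne0),
\end{equation}
where $R$ corresponds to $A_n(t)$.

For generic exponents and $t=\mathbf 1$, \eqref{X} and \eqref{honest} give $R_{11}(0)=Y_{12}(0)$. Hence $\tau_n(\mathbf 1)=D_n(f)$, by \eqref{Y12}. Lemma~\ref{lem:gauge} then shows that
\begin{equation}\label{taugauge}
\tau_n(t)=D_n(f)\,t^k\,\Delta(\tilde A(t))/\Delta(\tilde A)
\end{equation}
for every potential $\tilde A$, so that $\tau_n$ does not depend on the choice of $A_0$. Near any given exponents a choice of $S_j$ can be continued analytically in $(a,b)$: one multiplies it by the exponential of a cutoff function times the logarithm of the relative change in $Y_jX$. By density, $\tau_n$ is well defined and analytic for all $\Re(a_j+b_j)>-1$, and $\tau_n(\mathbf 1)=D_n(f)$ there.

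Now let $k\in\mathcal L$ and $p=\prod_j(1-z_j/z)^{k_j}$, so that $p(0)=\omega_k$. For the exponents $(a+k,b-k)$ the factors \eqref{symbol} become $f_+p/\omega_k$ and $f_-/p$. The new local solutions and the new matrix \eqref{X} are the conjugates of $Y_j$ and $Xp^{-\sigma_3}$ by $\omega_k^{-\sigma_3/2}$. A potential of type $1$ for $(a+k,b-k)$ is therefore a constant diagonal conjugate of a potential of type $p$ for $(a,b)$. From \eqref{taugauge} and density,
\[
\tau_n(t;a,b)=\omega_k^nt^k\,\tau_n(t;a+k,b-k).
\]
Since $\tau_n$ is homogeneous of degree zero, only the powers $t^k$ with $k\in\mathcal L$ occur in its Laurent series. We have proved the following.

\begin{theorem}\label{thm:exact}
Let $Z_n(a,b)$ be the constant term in the Laurent series of $\tau_n(t;a,b)$. Then $Z_n$ is analytic for $\Re(a_j+b_j)>-1$, and
\begin{equation}\label{exact}
\tau_n(t;a,b)=\sum_{k\in\mathcal L}\omega_k^nZ_n(a+k,b-k)\,t^k,\qquad
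D_n(f)=\sum_{k\in\mathcal L}\omega_k^nZ_n(a+k,b-k).
\end{equation}
Both series converge absolutely.
\end{theorem}

\section{Uniform expansions}\label{sec:uniform}

The function $Z_n$ is the mean of $\tau_n$ over any torus $|t_j|=\mathrm{const}_j$. We shall find a potential that is small on one such torus. Let $L\ge\Lambda$ be an integer, and let $P_j$ and $h_j$ be the functions \eqref{Ph} for the parameters $(a_j,b_j)$.

\subsection{The Liouville transformation}

Near $z_j$ we have
\begin{equation}\label{phi}
\rho=z_j^ne^{nx+\phi_j(x)}(-x)^{a_j}x^{-b_j},
\end{equation}
where
\begin{multline*}
\phi_j(x)=V_+(z)-V_-(z)+a_j\ln\frac{e^x-1}x-b_j\ln\frac{1-e^{-x}}x\\
+\sum_{i\ne j}\Bigl\{a_i\ln\Bigl(1-\frac z{z_i}\Bigr)-b_i\ln\Bigl(1-\frac{z_i}z\Bigr)\Bigr\}.
\end{multline*}
This function is analytic and $\OO(L)$ for $|x|\le6r$.

For bounded exponents the Whittaker functions can be taken with argument $nx$, as in \cite{DIK}. This fails here, because $h_j$ can be of order $n$. Instead we put
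\[
\zeta_j=nx\{1+\eta_j(x)\},
\]
with $\eta_j$ analytic and bounded by $\frac1{10}$ for $|x|<5r$. The only singularity of $h_j(\zeta_j)$ in $U_j(5r)$ is a pole at $z_j$. Let $g(z)$ be the sum over $j$ of the principal parts at these poles, so that $g$ is rational and $g(\infty)=0$. We determine all the $\eta_j$ together from
\begin{equation}\label{fixed}
\eta_j(x)=\frac{\Phi_j(x)-\Phi_j(0)}{nx},\qquad
\Phi_j=\phi_j-(a_j-b_j)\ln(1+\eta_j)+2g-2h_j(\zeta_j).
\end{equation}

For the moment let $n$ be complex, with $|n|\ge C_0L$. By Lemma~\ref{lem:LG}, $h_j(\zeta_j)=\OO(L^2/n)$ for $r\le|x|<5r$. Cauchy's formula and the maximum principle give
\begin{equation}\label{gbound}
g=\OO(L^2/n)\ \text{ in }\Omega,\qquad
\Phi_j=\OO(L)\ \text{ for }|x|<5r .
\end{equation}
The first equation of \eqref{fixed} thus involves an analytic map from the ball of radius $\frac1{10}$, in the supremum norm, into a ball of radius $\OO(L/n)$. By Cauchy's estimate this map is a contraction on the ball of radius $\frac1{20}$ when $C_0$ is large. Hence \eqref{fixed} has a solution $\eta=\OO(L/n)$, analytic in $1/n$, $a$ and $b$.

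\subsection{The Whittaker approximants}

Let $n$ again be a positive integer. Let $d$ be the least of $1$ and the distances of the $a_j$ and $b_j$ from the negative integers, and suppose that
\begin{equation}\label{range}
n\ge C_1L,\qquad d\ge e^{-n/C_1}.
\end{equation}
Define
\begin{equation}\label{nu}
\nu_j=in\theta_j+\ln\frac{\Gamma(1+a_j)}{\Gamma(1+b_j)}-(a_j-b_j)\ln n+\Phi_j(0).
\end{equation}
Stirling's formula and the reflection formula give $\ln|\Gamma(1+a_j)|=\Re(a_j)\ln L+\OO(L-\ln d)$, and likewise for $b_j$. Hence
\begin{equation}\label{renu}
\Re\nu_j=-\Re(a_j-b_j)\ln(n/L)+\OO(L-\ln d).
\end{equation}
In particular $|\Re\nu_j|/n$ is as small as we please when $C_1$ is large.

The function $\varpi_j=\nu_j+2h_j(\zeta_j)-2g$ is analytic in $U_j(5r)$. By \eqref{phi} and \eqref{fixed},
\begin{equation}\label{match}
\rho=e^{\varpi_j}\rho_0(\zeta_j)\qquad(|\Re x|<|\Im x|).
\end{equation}
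For other $x$ the two sides can differ only through the choice of branches, that is, by a factor $e^{\OO(L)}$. With the functions of Section~\ref{sec:LG} evaluated at $\zeta_j$, put
\begin{equation}\label{Q}
Q_j=\begin{cases}
(\hat u,v)\,e^{-\varpi_j\sigma_3/2}\mat10{\chi/\rho}1&(\Re x>0),\\[12pt]
(u,\hat v)\,e^{-\varpi_j\sigma_3/2}\mat1{\chi\rho}01&(\Re x<0).
\end{cases}
\end{equation}

We claim that $Q_jX^{-1}$ is a local solution. The triangular factors cancel, so it is analytic off the circle, and its determinant is $1$. By \eqref{conn} and \eqref{match}, both lines of \eqref{Q} equal $(u,v)e^{-\varpi_j\sigma_3/2}$ where $\chi=1$ and $|\Re x|<|\Im x|$. This gives \eqref{jump}. The first column is $y(\zeta_j)$ times an analytic function. By \cite[\S13.2(iii)]{DLMF}, the second column is bounded near $x=0$ by a multiple of $(1+|x|^{\Re(a_j+b_j)})|\ln|x||$. The claim follows.

Next consider $\hat Q_j=Q_je^{(\nu_j/2-g)\sigma_3}$ for $2r<|x|<4r$. It is given by \eqref{Q} with $\frac12\varpi_j$ replaced by $h_j(\zeta_j)$, and with $\rho$ replaced by $\hat\rho=\rho e^{2g-\nu_j}$. Here
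\[
\ln|\hat\rho|=n\Re x+\OO(L+|\Re\nu_j|).
\]
For $|\Re x|<\frac12r$ we have $\hat Q_j=(u,v)e^{-h_j\sigma_3}$. For $\Re x>\frac14r$, both $1/\hat\rho$ and $e^{-2h_j}/\rho_0$ are $\OO(e^{-cn})$. By \eqref{conn}, the analytic matrix $(\hat u,v)e^{-h_j\sigma_3}$ then differs from $(u,v)e^{-h_j\sigma_3}$ by $\OO(e^{-cn})$. The region $\Re x<-\frac14r$ is similar. Lemma~\ref{lem:LG} and Cauchy's estimates now give
\begin{equation}\label{Qhat}
\hat Q_j=P_j(\zeta_j)+\OO(\epsilon_L),\qquad \epsilon_L=(CL/n)^{L+1},
\end{equation}
in the $C^2$ norm on $\frac52r\le|x|\le3r$. The terms $e^{-cn}$ have been absorbed, as they may be since $\epsilon_L\ge e^{-n/C}$.

Fix a smooth function $\vartheta(|x|)$ that vanishes for $|x|\le\frac52r$ and equals $1$ near $|x|=3r$. Let $\tilde A$ be the potential of type $p=e^g$ defined by
\begin{equation}\label{choice}
Y_j=e^{\nu_j\sigma_3/2}Q_jX^{-1},\qquad
S_j=e^{\nu_j\sigma_3/2}\exp(\vartheta\ln\hat Q_j)\,e^{-\nu_j\sigma_3/2}.
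\end{equation}
Let $A^L$ equal $\hat S_j^{-1}\db\hat S_j$ in $\mathcal D_j$, where $\hat S_j=\exp\{\vartheta\ln P_j(\zeta_j)\}$, and let it vanish elsewhere. Unlike $\tilde A$, the matrix $A^L$ is analytic in $1/n$ for $|n|\ge C_0L$, and $\|A^L\|=\OO(L/n)$.

Put $w_j=t_je^{\nu_j}$, and let $\mathcal T$ be the torus $|w_1|=\dots=|w_m|=1$. For $t\in\mathcal T$, it follows from \eqref{far}, \eqref{gbound} and \eqref{renu} that $\tilde A(t)$ and its first derivatives are $\OO(e^{-cn})$ outside the disks. Together with \eqref{Qhat}, this gives
\begin{equation}\label{close}
\|\tilde A(t)-A^L(w)\|=\OO(\epsilon_L),\qquad
\|\tilde A(t)\|=\OO(L/n)\qquad(t\in\mathcal T).
\end{equation}
The function $e^g$ has no winding. By Lemma~\ref{lem:gauge}, $\tau_n(t)$ is therefore a nonzero constant multiple of $\Delta(\tilde A(t))$. From \eqref{small} we conclude that $Z_n\ne0$ and
\begin{equation}\label{ontorus}
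\tau_n(t)=Z_n(a,b)\{1+\OO(L^2/n^2)\}\qquad(t\in\mathcal T).
\end{equation}
Cauchy's inequality for the Laurent series \eqref{exact} then yields
\begin{equation}\label{cauchy}
|Z_n(a+k,b-k)|\le2|Z_n(a,b)|\,e^{k\cdot\Re\nu}
\qquad\text{for every }k\in\mathcal L .
\end{equation}

\subsection{The coefficients}

Let $R^L$ solve \eqref{dbar} for $A^L(w)$, and let $\langle\cdot\rangle$ denote the mean over $|w_j|=1$. The function
\begin{equation}\label{H}
H^L(n)=g(0)+\ln\frac{\langle R^L_{11}(0)\,\Delta(A^L(w))\rangle}
{\langle\Delta(A^L(w))\rangle}
=\sum_{s\ge1}\frac{H^L_s}{n^s}
\end{equation}
is analytic and $\OO(L^2/n)$ for $|n|\ge C_0L$. Hence $|H^L_s|\le(CL)^{s+1}$. In \eqref{rec} we have $R_{11}(0)=e^{g(0)}\tilde R_{11}(0)$, by Lemma~\ref{lem:gauge}. Averaging \eqref{rec} over $\mathcal T$ and using \eqref{close}, we obtain
\begin{equation}\label{ratio}
Z_{n+1}/Z_n=\exp\{H^L(n)+\OO(\epsilon_L)\}
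\end{equation}
under the conditions \eqref{range}.

Letting $n\to\infty$ in \eqref{ratio} shows that $H_s=H^L_s$ is independent of $L$ for $L\ge\max(\Lambda,s)$. The construction of $H^L$ requires nothing of the exponents except $|a_j|,|b_j|\le L$, and it is analytic in them. Thus $H_s$ is an entire function of $(a,b)$. The choice $L=\lceil\Lambda\rceil+s$ gives
\[
|H_s|\le\{C(\Lambda+s)\}^{s+1}.
\]
By Liouville's theorem, $H_s$ is a polynomial of degree at most $s+1$.

We calculate the first two coefficients. Put
\begin{equation}\label{lambda}
\lambda_j=\phi_j'(0)=\frac{a_j+b_j}2+z_j\{V_+'(z_j)-V_-'(z_j)\}
+\sum_{i\ne j}\frac{a_iz_j-b_iz_i}{z_j-z_i}.
\end{equation}
For fixed parameters, $\zeta_j=nx+\phi_j(x)-\phi_j(0)$ up to terms of order $1/n$. Apart from terms of order $n^{-3}$, the contribution of $z_j$ to $g(0)$ is therefore
\[
a_jb_jn^{-1}-a_jb_j\lambda_jn^{-2},
\]
plus $n^{-2}$ times a function of $(a_j,b_j)$ alone. The term of order $n^{-1}$ in $A^L$ is off-diagonal, so the logarithm in \eqref{H} is of order $n^{-2}$. At that order it does not involve the $\eta_j$, and terms that couple two disks carry a factor $w_i/w_j$ and have mean zero. Hence
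\[
H_1=\sum_ja_jb_j,\qquad H_2=\sum_j\{-a_jb_j\lambda_j+e(a_j,b_j)\},
\]
where $e$ does not depend on $m$, $V$ or the points $z_j$. For $m=1$ and $V=0$ we have $Z_n=D_n(f)$, and \cite{BS}
\[
\frac{D_{n+1}(f)}{D_n(f)}=\frac{\Gamma(n+1)\Gamma(n+1+a+b)}{\Gamma(n+1+a)\Gamma(n+1+b)} .
\]
Comparison gives $e(a,b)=-\frac12ab$.

Now let $J_s=H_s+(-1)^sH_1/s$. With the Bernoulli numbers $B_i$, where $B_1=-\frac12$, define
\begin{equation}\label{E}
E_s(a,b)=-\frac1s\sum_{i=0}^{s-1}(-1)^i\binom siB_iJ_{s+1-i}\qquad(s\ge1).
\end{equation}
Then $E_s$ is a polynomial of degree at most $s+2$, and
\begin{equation}\label{Ebound}
|E_s(a,b)|\le\{C(\Lambda+s)\}^{s+2},\qquad
E_1(a,b)=\sum_{j=1}^ma_jb_j\lambda_j .
\end{equation}

Given $N\ge1$, take $L=\lceil\Lambda\rceil+N$ and assume \eqref{range}. For every integer $l\ge n$, \eqref{ratio} gives
\[
\frac{Z_{l+1}(l+1)^{-H_1}}{Z_l\,l^{-H_1}}
=\exp\Bigl\{\sum_{s=2}^N\frac{J_s}{l^s}+\OO\Bigl(\frac{(CL)^{N+2}}{l^{N+1}}\Bigr)\Bigr\}.
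\]
We multiply these relations and use the Euler--Maclaurin formula
\[
\sum_{l\ge n}l^{-s}=\sum_{i=0}^{N-s}(-1)^iB_i\frac{(s+i-2)!}{i!\,(s-1)!}\,n^{1-s-i}
+\OO(N^{N-s}n^{-N})\qquad(2\le s\le N).
\]
The result is
\begin{equation}\label{almost}
Z_n=Z_\infty(a,b)\,n^{H_1}
\exp\Bigl\{\sum_{s=1}^{N-1}\frac{E_s}{n^s}+\OO\Bigl(\frac{(CL)^{N+2}}{n^N}\Bigr)\Bigr\},
\end{equation}
where $Z_\infty=\lim_{l\to\infty}Z_ll^{-H_1}$, the limit being taken with $a$, $b$ and $V$ fixed.

It remains to identify $Z_\infty$. Fix $V$. The limit is locally uniform on the connected open set where $\Re(a_j+b_j)>-1$ and $d>0$, so $Z_\infty$ is analytic there. Suppose that all $|a_j|,|b_j|<\frac1{10}$, and let $n\to\infty$ with $L$ fixed. By \eqref{nu} the numbers $|e^{\pm\nu_j}|$ grow no faster than $n^{1/5}$, and so \eqref{close} implies $\|\tilde A(\mathbf 1)\|\to0$. Hence $D_n(f)/Z_n=\tau_n(\mathbf 1)/Z_n\to1$. By \eqref{Ehr}, $Z_\infty n^{H_1}=F_n$ for these exponents. By analytic continuation the same holds on the whole set.

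\subsection{Main expansions and an example}

Let $F_n$ be given by \eqref{FH}, $Z_n$ by Theorem~\ref{thm:exact}, and the polynomials $E_s$ by \eqref{H} and \eqref{E}. From \eqref{almost} we have the following.

\begin{theorem}\label{thm:block}
There is a constant $C$ such that, if $N\ge1$, $n\ge C(\Lambda+N)$, and every $a_j$ and $b_j$ is at distance at least $e^{-n/C}$ from the negative integers, then
\[
Z_n(a,b)=F_n(a,b)\exp\Bigl\{\sum_{s=1}^{N-1}\frac{E_s(a,b)}{n^s}+\delta_N\Bigr\},
\qquad|\delta_N|\le\frac{\{C(\Lambda+N)\}^{N+2}}{n^N}.
\]
Each $E_s$ has degree at most $s+2$ and satisfies \eqref{Ebound}.
\end{theorem}

For the determinant itself, put
\begin{equation}\label{T}
T_k=\omega_k^n\,F_n(a+k,b-k)\exp\Bigl\{\sum_{s=1}^{N-1}\frac{E_s(a+k,b-k)}{n^s}\Bigr\}.
\end{equation}
This term vanishes when some $a_j+k_j$ or $b_j-k_j$ is a negative integer. To include such exponents we measure the error against an envelope. Let $\env T_k$ be the maximum of $|T_k|$ when each $a_j$ and $b_j$ is varied by at most $n^{-2}$.

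\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $r$ and $z_1,\dots,z_m$, with the following property. Let $\Re(a_j+b_j)\ge-1+n^{-1}$ for all $j$, and let $K$ and $N$ be integers such that
\[
C\Lambda\le K\le\frac nC,\qquad1\le N\le K,\qquad
\varepsilon:=\frac{(CK)^{N+2}}{n^N}\le1 .
\]
Then
\begin{equation}\label{main}
\Bigl|D_n(f)-\sum_{k\in\mathcal L,\ |k|\le K}T_k\Bigr|
\le\varepsilon\sum_{k\in\mathcal L,\ |k|\le K}\env T_k .
\end{equation}
In particular, for large $n$ the choice $K=N=\lfloor n/(3C)\rfloor$ is admissible whenever $\Lambda\le n/(4C^2)$, and it gives $\varepsilon\le e^{-cn}$.
\end{theorem}

\begin{proof}
First suppose only that $\Re(a_j+b_j)>-1$, but that all $a_j$ and $b_j$ are at distance at least $\frac13n^{-2}$ from $\mathbb Z$. When $C$ is large, Theorem~\ref{thm:block} applies to every term of \eqref{exact} with $|k|\le K$, with $\Lambda$ replaced by $2K$. Each such term differs from $T_k$ by at most $\frac12\varepsilon|T_k|$.

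Now let $|k|>K$, and put $\hat k=k/|k|$. Choose $k^0\in\mathcal L$ within a distance $m$ of $\frac12K\hat k$. We apply \eqref{cauchy} at the exponents $(a+k^0,b-k^0)$, with $L=K$. For these exponents \eqref{renu} gives
\[
\Re\nu=-\{K\hat k+\OO(\Lambda)\}\ln(n/K)+\OO(K+\ln n).
\]
Since $K/\Lambda$ and $n/K$ are at least $C$, we have for large $C$
\[
\Re\nu=-K\ln(n/K)\,(\hat k+e_1),\qquad
k-k^0=(|k|-\tfrac12K)(\hat k+e_2),
\]
with vectors $e_1$ and $e_2$ of length at most $\frac1{10}$. It follows that
\[
|Z_n(a+k,b-k)|\le2(K/n)^{K|k|/3}\,|Z_n(a+k^0,b-k^0)| .
\]
As $|k^0|\le K$, the terms with $|k|>K$ have a sum of modulus at most
\[
(K/n)^K\max_{|k|\le K}|T_k|\le\tfrac12\varepsilon\max_{|k|\le K}|T_k| .
\]
This proves \eqref{main} in the present case, with $|T_k|$ in place of $\env T_k$.

In general, surround each $a_j$ and $b_j$ by a circle of radius $\frac13n^{-2}$ or $n^{-2}$, chosen so that its distance from $\mathbb Z$ is at least $\frac13n^{-2}$. The difference on the left of \eqref{main} is analytic on the closed polydisk bounded by these circles. The first part of the proof applies on the product of the circles, with $\Lambda$ replaced by $2\Lambda$. The maximum principle completes the proof.
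\end{proof}

\begin{remark}
Taking $N=1$ and $K=\lceil C\Lambda\rceil$ gives the Basor--Tracy sum with $\varepsilon=\OO(\Lambda^3/n)$, which tends to zero for $\Lambda=o(n^{1/3})$. More generally, $N-1$ coefficients suffice for $\Lambda=o(n^{N/(N+2)})$. An error relative to $D_n(f)$ cannot be expected, since the terms of the sum may cancel.
\end{remark}

\begin{remark}
The envelope matters only very near the zeros of $T_k$. If all $a_j+k_j$ and $b_j-k_j$ are at distance at least $1/n$ from the negative integers, then the logarithmic derivatives of $T_k$ are $\OO(Kn)$, and so $\env T_k=\OO(|T_k|)$. We have not computed the constant $C$, and the theorem does not cover merging singularities.
\end{remark}

\begin{remark}
Each $E_s$ is found by finitely many operations on Laurent series. Equation \eqref{fixed} is solved by iteration in powers of $1/n$. The problem for $A^L(w)$ is equivalent to one with the meromorphic jumps $w_j^{\sigma_3/2}P_j(\zeta_j)w_j^{-\sigma_3/2}$, expanded in powers of $1/n$, on the curves $\partial\mathcal D_j$. It is solved order by order by taking principal parts. The dependence of $\Delta$ on $w$ then follows from residues, as in \eqref{tder} with the last integral absent.
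\end{remark}

As a check, let $f=|1-z^2|^2$, so that $V=0$, $z_1=1$, $z_2=-1$ and $a=b=(1,1)$. The matrix splits into two tridiagonal blocks, and
\[
D_n(f)=\bigl(\lfloor\tfrac12n\rfloor+1\bigr)\bigl(\lceil\tfrac12n\rceil+1\bigr)
=\tfrac14n^2+n+\tfrac78+\tfrac18(-1)^n .
\]
From \eqref{FH} and \eqref{Ebound}, $F_n=\frac14n^2$ and $E_1=4$, which gives the first two terms. The shifts $k=\pm(1,-1)$ each have leading term $\frac1{16}(-1)^n$, and all other $T_k$ vanish.

\section{Positive symbols and orthogonal polynomials}\label{sec:positive}

Suppose now that $b_j=\overline{a_j}$ and that $V$ is real on the unit circle, so that $f\ge0$. The exponents are then generic, and $d\ge\frac12$. We show that a single term of \eqref{exact} dominates. Take $L=\lceil\Lambda\rceil$.

For a function $\phi$ write $\phi^*(x)=\overline{\phi(-\bar x)}$, which corresponds to reflection in the circle. Then $\phi_j^*=-\phi_j$. If $\eta_j^*=\eta_j$ for all $j$, then \eqref{Ph} gives $\{h_j(\zeta_j)\}^*=-h_j(\zeta_j)$. The rational function $g+g^*$ has no poles, and so it equals the real constant $g(0)$. Hence $\Phi_j^*=2g(0)-\Phi_j$, and the iteration \eqref{fixed} preserves the condition $\eta^*=\eta$. The fixed point therefore satisfies this condition, and $\Re\Phi_j(0)=g(0)$. By \eqref{nu},
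\[
\Re\nu_1=\dots=\Re\nu_m=g(0).
\]
Thus $e^{-g(0)}\mathbf 1\in\mathcal T$. By homogeneity and \eqref{ontorus}, $D_n(f)=Z_n\{1+\OO(\Lambda^2/n^2)\}$.

In the same way, \eqref{small} and \eqref{close} show that the solution for $\tilde A(\mathbf 1)$ has the form
\[
\tilde R=e^{g(0)\sigma_3/2}\{I+\OO(\Lambda/n)\}e^{-g(0)\sigma_3/2}.
\]
By \eqref{choice}, so does the analytic matrix $YY_j^{-1}=\tilde RS_j^{-1}$ in $\mathcal D_j$. The first column of $Y_j$ is $z^ne^{-\zeta_j-\varpi_j/2}\zeta_j^{b_j}f_-^{-1}e^{\nu_j\sigma_3/2}y(\zeta_j)$. On reading off $\pi_n=Y_{11}$ from \eqref{honest}, and applying Theorem~\ref{thm:block}, we arrive at the following.

\begin{theorem}\label{thm:pos}
Let $b_j=\overline{a_j}$ with $\Re a_j>-\frac12$, and let $V$ be real on the unit circle. For $N\ge1$ and $n\ge C(\Lambda+N)$,
\begin{equation}\label{pos}
D_n(f)=F_n(a,b)\exp\Bigl\{\sum_{s=1}^{N-1}\frac{E_s(a,b)}{n^s}
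+\OO\Bigl(\frac{\{C(\Lambda+N)\}^{N+2}}{n^N}+\frac{\Lambda^2}{n^2}\Bigr)\Bigr\}.
\end{equation}
In $\mathcal D_j$ the monic orthogonal polynomial is
\begin{multline}
\pi_n(z)=\Gamma(1+a_j)\frac{z^n\zeta_j^{b_j}}{f_-(z)}\,e^{g(z)-h_j(\zeta_j)-\zeta_j}\\
\times\bigl\{\mathbf M(1+a_j,1+2\alpha_j,\zeta_j)\,\mathsf A_j(z)
+\mathbf M(a_j,1+2\alpha_j,\zeta_j)\,\mathsf B_j(z)\bigr\}.
\end{multline}
Here $\zeta_j^{b_j}/f_-$ is continued analytically from $|z|>1$, and $\mathsf A_j=1+\OO(\Lambda/n)$ and $\mathsf B_j=\OO(\Lambda/n)$ are analytic in $\mathcal D_j$. Outside the disks,
\begin{equation}
\pi_n(z)=\chi_-\frac{z^ne^{g(z)}}{f_-(z)}\{1+\OO(\Lambda/n)\}
+\chi_+\frac{e^{g(0)-g(z)}}{f_+(z)}\,\OO(\Lambda/n),
\end{equation}
where $(\chi_-,\chi_+)=(1,\chi)$ for $|z|\ge1$ and $(\chi,1)$ for $|z|\le1$.
\end{theorem}

With $N=\lceil4\ln n\rceil$, the relative error in \eqref{pos} is $\OO(\Lambda^2/n^2)$ throughout a range $\Lambda\le cn$. A single term thus gives an asymptotic equivalent of $D_n(f)$ whenever $\Lambda=o(n)$.

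Lastly, let $V=0$ and $a_j=b_j=\alpha_j\ge0$. Then $D_n(f)$ is a joint moment for a Haar distributed unitary matrix $\mathsf U$ of order $n$. From \eqref{lambda}, $\lambda_j=\sum_i\alpha_i$ for every $j$. With $\alpha=\max_j\alpha_j\le cn$, the case $N=2$ of \eqref{pos} becomes
\begin{multline}
\mathbb E\prod_{j=1}^m|\det(z_jI-\mathsf U)|^{2\alpha_j}
=\prod_{j=1}^mn^{\alpha_j^2}\frac{G(1+\alpha_j)^2}{G(1+2\alpha_j)}
\prod_{i<j}|z_i-z_j|^{-2\alpha_i\alpha_j}\\
\times\exp\Bigl\{\frac1n\Bigl(\sum_j\alpha_j\Bigr)\Bigl(\sum_j\alpha_j^2\Bigr)
+\OO\Bigl(\frac{(1+\alpha)^4}{n^2}\Bigr)\Bigr\}.
\end{multline}
For $1\le\alpha\le cn$ and small $c$, the last exponent lies between two positive multiples of $\alpha^3/n$. In the range $\alpha\le cn$, therefore, the uncorrected formula \eqref{Ehr} holds if and only if $\alpha=o(n^{1/3})$.

\end{document}
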